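\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newcommand{\dib}{\bar\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Le}{\mathcal L}
\newcommand{\He}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\begin{document}
\title[Embedding and complexification of CR manifolds]{Embedding and complexification of compact weakly pseudoconvex CR manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a compact, pseudoconvex-oriented, abstract CR manifold of hypersurface type embeds in some $\C^N$ if and only if it carries a strictly plurisubharmonic function and $\dib_b$ has closed range. The last condition is redundant in dimension $\geq5$. In particular, in dimension $\geq 5$, every such manifold of finite type embeds and is the smooth boundary of a complex manifold.
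\end{abstract}
\maketitle

\section{Introduction}
By a theorem of Baracco \cite{B12}, a compact, pseudoconvex-oriented CR submanifold $M\subset\C^N$ of hypersurface type is the smooth boundary of a complex manifold, and its operator $\dib_b$ has closed range. (For $q$-convex ambient manifolds, see Baracco and Tumanov \cite{BT20}.) The embedding is the starting point of the proof, and one would like to replace it by conditions which can be read on $M$ itself.

For strongly pseudoconvex $M$ the answer is classical. In dimension $\geq5$, $M$ always embeds (Boutet de Monvel \cite{BM75}). In dimension $3$, it embeds exactly when $\dib_b$ has closed range (Burns \cite{Bu79}, Kohn \cite{K86}). When the Levi form degenerates, the results known to us need finite type and further restrictions. Christ \cite{Ch89} embeds $3$-dimensional manifolds of finite type with closed range. Cho \cite{Cho02} realizes manifolds of finite type locally as hypersurfaces, provided that the dimension is $\geq7$ and at most one Levi eigenvalue degenerates. On the other hand, the $L^2$ theory of Nicoara \cite{N06} has been carried over by Khanh and Raich \cite{KR20} to abstract manifolds of dimension $\geq5$ with a strictly plurisubharmonic function.

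We give a complete answer, with no assumption on the type or on the rank of the Levi form. Precisely, we show that $M$ embeds if and only if it has a strictly plurisubharmonic function and $\dib_b$ has closed range (Theorem~\ref{main}). In dimension $\geq5$, Baracco's complexification thus exists for every abstract $M$ with such a function. In dimension $3$, we obtain the converse of his closed range theorem. We also show that finite type forces the existence of a strictly plurisubharmonic function. Hence Boutet de Monvel's theorem holds for all pseudoconvex-oriented manifolds of finite type (Theorem~\ref{ft}).

As in \cite{BM75}, we correct an approximate CR function $e^{i\sigma w}$, where $w$ is a formal CR coordinate and $\sigma$ is large. At a weakly pseudoconvex point this function does not peak, and there may be no subelliptic estimate. However, it stays bounded on a ball of radius $\sigma^{-1/3}$. The missing decay can then be supplied by a logarithmic weight of H\"ormander--Bombieri type, regularized at a scale between $\sigma^{-1/2}$ and $\sigma^{-1/3}$. At such a scale the weight is still compatible with the microlocal method of Kohn \cite{K86} and Kohn--Nicoara \cite{KN06}, from which we take the use of opposite weights on the two halves of the characteristic set.

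\section{Embedding, complexification and closed range of $\dib_b$}
Throughout, $M$ is a smooth, compact, connected manifold of dimension $2n+1\geq3$ with a CR structure of hypersurface type. This is an involutive subbundle $T^{1,0}M\subset\C TM$ of rank $n$ which meets its conjugate $T^{0,1}M$ only in $0$. We write $T^\C M$ for the underlying real bundle and $J$ for its complex structure. We assume that $M$ is \emph{pseudoconvex-oriented}: there is a real $1$-form $\theta$ with kernel $T^\C M$ whose Levi form $\Le(L,L')=i\theta([L,\bar L'])$ is positive semidefinite on $T^{1,0}M$. We fix a real vector field $T$ with $\theta(T)=1$ and a Riemannian metric which is Hermitian on $T^\C M$.

For sections $L,L'$ of $T^{1,0}M$, write $[L,\bar L']=-i\Le(L,L')T+W+\bar W'$ with $W,W'\in T^{1,0}M$. The Hessian of a real function $\phi$ is the Hermitian form
$$
\He\phi(L,L')=L\bar L'\phi+\bar L'L\phi+W\phi-\bar W'\phi .
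$$
Changing $T$ alters it by a multiple of $\Le$. If $\zeta$ is a CR map into $\C^N$ and $\Phi$ is real, then
\begin{equation}\label{chain}
\He(\Phi\circ\zeta)(L,L)=2\sum_{a,b}\Phi_{a\bar b}\,L\zeta_a\overline{L\zeta_b}-2\Im\Big(\sum_a\Phi_aT\zeta_a\Big)\Le(L,L).
\end{equation}
A smooth function $\lambda$ is \emph{strictly plurisubharmonic} if $\He\lambda(L,L)>0$ whenever $L\neq0$ and $\Le(L,L)=0$. By compactness this means that, after rescaling $\lambda$,
\begin{equation}\label{psh}
\He\lambda+C_0\Le\geq1
\end{equation}
for some $C_0>0$. By \emph{closed range} we mean that the maximal operator $\dib_b:L^2(M)\to L^2_{0,1}(M)$ has closed range. We use the following known facts.

\begin{Pro}\label{known}
{\rm (i) (Baracco \cite{B12}, with its erratum; see also \cite[Theorem 1 and Corollary 1]{BS17})} If $M\subset\C^N$, then $M$ is the smooth boundary, from the pseudoconvex side, of a compact complex manifold with boundary which near $M$ is a complex submanifold of $\C^N$, smooth up to $M$.

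{\rm (ii) (Kohn \cite[Section 5]{K86})} If $M$ is the smooth pseudoconvex boundary of a compact complex manifold which has a smooth function strictly plurisubharmonic near $M$, then $\dib_b$ has closed range.

{\rm (iii) (Nicoara \cite{N06}; Khanh--Raich \cite{KR20} for abstract $M$)} If $n\geq2$ and $M$ has a strictly plurisubharmonic function, then $\dib_b$ has closed range.
\end{Pro}

Here is our main result.

\begin{Thm}\label{main}
Let $M$ be a smooth, compact, connected, abstract CR manifold of hypersurface type, pseudoconvex-oriented, of dimension $2n+1\geq3$. The following are equivalent.
\begin{itemize}
\item[(a)] $M$ has a strictly plurisubharmonic function and, if $n=1$, $\dib_b$ has closed range.
\item[(b)] $M$ has a smooth CR embedding into some $\C^N$.
\item[(c)] $M$ is the smooth boundary, from the pseudoconvex side, of a compact complex manifold which has a smooth function strictly plurisubharmonic near $M$.
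\end{itemize}
\end{Thm}

\begin{Rem}
The new implication is (a)$\Rightarrow$(b). If $M$ is strongly pseudoconvex, then every function is strictly plurisubharmonic in our sense, and we recover the theorem of Boutet de Monvel, Burns and Kohn. Neither condition in (a) can be omitted: Rossi's sphere does not embed (cf. \cite{Bu79}), and neither does $S^3\times\mathbb P^1$. Since \eqref{psh} is an open condition, for $n\geq2$ embeddability persists under small pseudoconvex-oriented deformations. It also passes to finite coverings.
\end{Rem}

The embedding comes from an interpolation theorem. Recall that formal integrability and Borel's lemma provide, near each $p\in M$, smooth functions $\zeta=(z_1,\dots,z_n,w)$ with the following properties (cf. \cite{BM75}): $\zeta(p)=0$, $dw(p)=\theta(p)$, the form $\dib_b\zeta$ is flat at $p$ (that is, it vanishes to infinite order), and $x=(\Re z,\Im z,t)$, with $t=\Re w$, is a system of coordinates. We call $\zeta$ \emph{formal CR coordinates}. We have $\Im w=O(|x|^2)$. After subtracting from $w$ a holomorphic quadratic polynomial in $\zeta$, the quadratic part of $\Im w$ is a Hermitian form in $z$. By \eqref{chain}, this form is $\frac12\Le_p$. We may therefore assume that
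\begin{equation}\label{cubic}
\Im w=O(|x|^2),\qquad \Im w\geq-C|x|^3 .
\end{equation}

\begin{Thm}\label{jets}
Assume that $M$ has a strictly plurisubharmonic function and that $\dib_b$ has closed range. Let $p_1,\dots,p_l$ be distinct points, with formal CR coordinates $\zeta^1,\dots,\zeta^l$. For any $k\geq0$ and any holomorphic polynomials $q_1,\dots,q_l$, there is a CR function $F\in C^\infty(M)$ which has the same $k$-jet as $q_\nu(\zeta^\nu)$ at $p_\nu$ for every $\nu$.
\end{Thm}

This is proved in Section~\ref{s3}.

\begin{proof}[Proof of Theorem~\ref{main}]
Proposition~\ref{known}\,(i), with the function $|z|^2$, gives (b)$\Rightarrow$(c). Proposition~\ref{known}\,(ii) and \eqref{chain} give (c)$\Rightarrow$(a).

Assume (a). By Proposition~\ref{known}\,(iii), Theorem~\ref{jets} applies for every $n$. So for each $p$ there are $n+1$ global CR functions with the $1$-jets of $\zeta$ at $p$, and they embed a neighborhood of $p$. Take a finite cover by such neighborhoods $M_j$. Again by Theorem~\ref{jets}, finitely many CR functions separate all pairs in the compact set $(M\times M)\setminus\bigcup_j(M_j\times M_j)$. Together, these functions give a smooth embedding which is a CR map. The image has dimension $2n+1$, hence CR dimension at most $n$, so its induced CR structure is that of $M$.
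\end{proof}

\section{Singular weights and interpolation by CR functions}\label{s3}
In this section the hypotheses of Theorem~\ref{jets} are in force, and $\lambda$ satisfies \eqref{psh}. For a smooth real function $\phi$ put
$$
D=e^{-\phi}\dib_be^{\phi}=\dib_b+\dib_b\phi\wedge\,,
$$
and let $D^*$ be its adjoint for the unweighted norm $\|\cdot\|$. Let $\nabla$ be a unitary connection on the bundles of $(0,q)$-forms. In an orthonormal frame $L_1,\dots,L_n$, a Hermitian form acts on $(0,1)$-forms by $(\Le v)_k=\sum_j\Le(L_j,L_k)v_j$. We first recall the basic estimate (cf. \cite{KR20}).

\begin{Lem}
There is $C$, independent of $\phi$, such that for $(0,1)$-forms $v$ and functions $u$ in $H^1$,
\begin{align}
\Re(-i\Le\nabla_Tv,v)+(\He\phi\,v,v)&\leq C(\|Dv\|^2+\|D^*v\|^2+\|v\|^2),\label{b+}\\
\Re(i(\tr\Le)Tu,u)-((\tr\He\phi)u,u)&\leq C(\|Du\|^2+\|u\|^2).\label{b-}
\end{align}
\end{Lem}

\begin{proof}
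By density and a partition of unity $\sum\chi_j^2=1$, we may take $u,v$ smooth and supported in the domain of a frame. Put $X_j=\bar L_j+\bar L_j\phi$ and $Y_j=-L_j+L_j\phi$. Modulo terms of order zero which do not involve $\phi$, we have $X_j^*=Y_j$, $(Dv)_{jk}=X_jv_k-X_kv_j$ and $D^*v=\sum Y_jv_j$. By the definition of $\He$,
$$
[X_k,Y_j]=-i\Le(L_j,L_k)T+\He\phi(L_j,L_k)+\sum_l(a^l_{jk}X_l+b^l_{jk}Y_l),
$$
with coefficients independent of $\phi$. Integration by parts gives
\begin{align*}
\sum_{j<k}\|X_jv_k-X_kv_j\|^2+\Big\|\sum_j Y_jv_j\Big\|^2&=\sum_{j,k}\|X_kv_j\|^2\\
&\quad+\Re\sum_{j,k}([X_k,Y_j]v_j,v_k)+E .
\end{align*}
The error $E$ and the contribution of $a^l_{jk},b^l_{jk}$ are bounded by $C\|v\|(\|v\|+\sum\|X_kv_j\|)$, once each $Y_l$ is moved to the other factor. Absorbing them gives \eqref{b+}. In the same way, \eqref{b-} follows from
$$
\sum_j\|X_ju\|^2=\sum_j\|Y_ju\|^2-\Re\sum_j([X_j,Y_j]u,u)+E .\qedhere
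$$
\end{proof}

We use the standard semiclassical calculus, with a small parameter $h$ (cf. \cite{Zw12}). Fix $\delta=2/5<1/2$. The class $\Psi^a_\delta$ consists of the operators whose local symbols have derivatives $\partial_x^\alpha\partial_\xi^\beta$ of size $O(h^{-\delta(|\alpha|+|\beta|)}\langle\xi\rangle^{a-|\beta|})$. The class $\Psi^a$ is defined with $0$ in place of $\delta$. We put
$$
\Lambda=1+h^2\nabla^*\nabla,\qquad \|y\|_s=\|\Lambda^{s/2}y\|,
$$
and keep $\|\cdot\|_{H^s}$ for the ordinary Sobolev norm. Let $\Sigma^\pm=\pm\R^+\theta$ be the two halves of the characteristic set. An operator is \emph{smoothing near} $\Sigma^\pm$ if its symbols satisfy the estimates of order $-\infty$ in a conic neighborhood of $\Sigma^\pm$.

Fix self-adjoint operators $P^\pm\in\Psi^0$ which preserve the degree of forms and have scalar principal symbols. We choose them with microsupport in $\{\pm\xi(T)\geq\max(2,c|\xi|)\}$ for some $c>0$, and microlocally equal to the identity for large $|\xi|$ in a conic neighborhood of $\Sigma^\pm$.

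A family of weights $\phi=\phi_h$ is \emph{admissible} if
\begin{equation}\label{adm}
|\partial^\alpha\phi|\leq C_\alpha h^{-\delta|\alpha|}\qquad(|\alpha|\geq1).
\end{equation}
From now on $s$ is a positive even integer. The constants $C_s$ depend only on $M$ and $s$. The constants $C$, and the meaning of ``$h$ small'', may also depend on the $C_\alpha$. No constant depends on $h$.

For admissible $\phi$, the operator $h(D+D^*)$ differs from $h(\dib_b+\dib_b^*)$ by an element of $h^{1-\delta}\Psi^0_\delta$. It is therefore elliptic where $|\xi|_{T^\C M}|\geq c\langle\xi\rangle$, for any fixed $c>0$ and small $h$. Let $E\in\Psi^0_\delta$ be smoothing near $\Sigma^+\cup\Sigma^-$, and let $S$ be a fixed bundle endomorphism. The elliptic parametrix gives, for $y\in L^2$,
\begin{equation}\label{ell}
\|Ey\|_s\leq C\big(\|(D+D^*+S)y\|_s+\|y\|\big).
\end{equation}

\begin{Lem}\label{reg}
For every $s$ there is $K_s>0$ with the following property. Let $\phi$ be admissible and satisfy
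\begin{equation}\label{pos}
\He\phi+h^{-1}\Le\geq K_s .
\end{equation}
Let $v\in L^2_{0,1}$ satisfy $Dv=0$, $u:=D^*v\in L^2$ and $f:=Du\in H^s$. Then, for small $h$,
\begin{equation}\label{reg+}
\|P^+v\|_s+\|P^+u\|_s\leq C(\|f\|_s+\|u\|+\|v\|).
\end{equation}
Moreover, if $Q\in\Psi^0_\delta$ is smoothing near $\Sigma^+$, then for functions $U\in L^2$ and small $h$,
\begin{equation}\label{reg-}
\|QU\|_s\leq C(\|\dib_bU\|_s+\|U\|).
\end{equation}
\end{Lem}

\begin{proof}
Put $R=\|f\|_s+\|u\|+\|v\|$ and, for $0<\eps\leq1$,
$$
A=\Lambda^{s/2}(1+\eps\Lambda)^{-1-s/2},\qquad B=AP^+ .
$$
The family $A$ is bounded in $\Psi^s$, and each member has order $-2$. In particular $Bu,Bv\in H^2$. All the estimates below are uniform in $\eps$.

The principal symbol $a$ of $A$ is scalar and satisfies $|\partial_x^\alpha\partial_\xi^\beta a|\leq C_{\alpha\beta}\,a\langle\xi\rangle^{-|\beta|}$. Hence $[\dib_b,A]A^{-1}$ has $L^2$ norm at most $C_s$. By \eqref{adm}, $[\dib_b\phi\wedge,A]A^{-1}$ has norm at most $Ch^{1-2\delta}$, which is $\leq1$ for small $h$. The same holds with the adjoints of $\dib_b$ and $\dib_b\phi\wedge$.

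The commutators $[D,P^+]$ and $[D^*,P^+]$ belong to $\Psi^0_\delta$ and are smoothing near $\Sigma^+\cup\Sigma^-$. If $-S$ is the projection on degree $0$, then $(D+D^*+S)(u+v)=f$. So \eqref{ell} bounds the $\|\cdot\|_s$ norm of these commutators, applied to $u$ or $v$, by $CR$. Since $[D,B]=([D,A]A^{-1})B+A[D,P^+]$, and likewise for $D^*$, we obtain
\begin{equation}\label{comm}
\|[D,B]y\|+\|[D^*,B]y\|\leq C_s\|By\|+CR\qquad(y=u,v).
\end{equation}
Next, $u=D^*v$ and $Du=f$ give
$$
\|Bu\|^2=(Bv,Bf)+(Bv,[D,B]u)-([D^*,B]v,Bu).
$$
By \eqref{comm}, it follows that $\|Bu\|\leq C_s\|Bv\|+CR$. Using $Dv=0$ and \eqref{comm} again,
\begin{equation}\label{graph}
\|DBv\|+\|D^*Bv\|\leq C_s\|Bv\|+CR .
\end{equation}

Choose $\tilde P\in\Psi^0$ with real scalar principal symbol $\tilde p$ supported in $\{\xi(T)\geq1\}$, and equal to the identity near the microsupport of $P^+$. Then $(I-\tilde P)B$ is smoothing, with bounds $O(h^\infty)$. The operator $\tilde P^*\Le(-ih\nabla_T-1)\tilde P\in\Psi^1$ has the nonnegative principal symbol $\tilde p^2(\xi(T)-1)\Le$. By the sharp G\aa rding inequality for systems \cite[Theorem 18.6.14]{H85}, its real part is bounded below by $-C_sh$. Thus
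$$
\Re(-i\Le\nabla_TBv,Bv)\geq h^{-1}(\Le Bv,Bv)-C_s\|Bv\|^2-CR^2 .
$$
Together with \eqref{b+}, \eqref{pos} and \eqref{graph}, this yields
$$
K_s\|Bv\|^2\leq C_s\|Bv\|^2+CR^2 .
$$
Since $C_s$ does not depend on $\phi$, we may choose $K_s=C_s+1$. Then $\|Bv\|+\|Bu\|\leq CR$, and letting $\eps\to0$ gives \eqref{reg+}.

To prove \eqref{reg-}, take instead the weight $-K\lambda$ with $K$ a large constant. Put $u=e^{K\lambda}U$, $B=AP^-$ and $R=\|Du\|_s+\|u\|$. As in \eqref{comm}, we have $\|DBu\|\leq C_s\|Bu\|+CR$. G\aa rding's inequality, now on $\{\xi(T)\leq-1\}$, gives
$$
\Re(i(\tr\Le)TBu,Bu)\geq h^{-1}((\tr\Le)Bu,Bu)-C_s\|Bu\|^2-CR^2 .
$$
By \eqref{psh}, $K\tr\He\lambda+h^{-1}\tr\Le\geq K$ for small $h$. So \eqref{b-} gives $K\|Bu\|^2\leq C_s\|Bu\|^2+CR^2$, whence $\|P^-u\|_s\leq CR$ if $K$ is large. Finally, $Qe^{-K\lambda}(I-P^-)$ is smoothing near $\Sigma^+\cup\Sigma^-$, so \eqref{ell} controls the rest of $QU$.
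\end{proof}

The closed range hypothesis enters only through the next lemma.

\begin{Lem}\label{solve}
Let $\phi$ be admissible and satisfy \eqref{pos}, and put $\mu=\max|\phi|$. Let $G=\dib_bg$ with $g$ smooth, and put $f=e^{-\phi}G$. Let $U$ be the solution of $\dib_bU=G$ which minimizes $\|e^{-\phi}U\|$. Then, for small $h$,
\begin{align}
\|U\|_s&\leq Ce^{4\mu}\|G\|_s,\label{crude}\\
\|e^{-\phi}U\|^2&\leq C\|f\|_s\|f\|_{-s}+Ce^{4\mu}\big(\|f\|_{-s}^2+\|(I-P^+)f\|^2\big).\label{fine}
\end{align}
\end{Lem}

\begin{proof}
Put $u=e^{-\phi}U$, so that $Du=f$ and $u\perp\ker D$. Since $\dib_b$ has closed range, $\|u\|\leq Ce^\mu\|G\|$. Also, $D$ has closed range with constant $Ce^{2\mu}$. Hence $u=D^*v$ with $v$ in the range of $D$ and $\|v\|\leq Ce^{2\mu}\|u\|$. In particular $Dv=0$.

Note that $e^{-\mu}e^{\pm\phi}\in\Psi^0_\delta$. By \eqref{reg+}, $\|P^+u\|_s\leq Ce^{3\mu}\|G\|_s$. By \eqref{reg-} with $Q=e^{-\mu}(I-P^+)e^{-\phi}$, the same bound holds for $(I-P^+)u$. This proves \eqref{crude}. Next, by \eqref{reg+},
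\begin{align*}
\|u\|^2=(f,v)&\leq\|f\|_{-s}\|P^+v\|_s+\|(I-P^+)f\|\,\|v\|\\
&\leq C\|f\|_{-s}\|f\|_s+Ce^{2\mu}\big(\|f\|_{-s}+\|(I-P^+)f\|\big)\|u\|,
\end{align*}
and \eqref{fine} follows.
\end{proof}

\begin{Lem}\label{dense}
The smooth CR functions are dense in the space $\mathcal O^s$ of CR functions of class $H^s$.
\end{Lem}

\begin{proof}
Take $\phi=K\lambda$ with $K=\max(K_s,K_{s+2})$, and fix $h$ small. Let $F\in\mathcal O^s$. By Friedrichs' lemma there are smooth $g_j$ with $g_j\to F$ and $\dib_bg_j\to0$ in $H^s$. By \eqref{crude}, the corresponding solutions $U_j$ lie in $H^{s+2}$ and tend to $0$ in $H^s$. Thus $g_j-U_j\in\mathcal O^{s+2}$ tends to $F$, and $\mathcal O^{s+2}$ is dense in $\mathcal O^s$ for every $s$.

Now choose successively $F_0=F$ and $F_{j+1}\in\mathcal O^{s+2j+2}$ within $2^{-j}\eps$ of $F_j$ in $H^{s+2j}$. This sequence converges to a smooth CR function within $2\eps$ of $F$.
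\end{proof}

\begin{proof}[Proof of Theorem~\ref{jets}]
By linearity we may assume $q_2=\dots=q_l=0$. Write $\zeta=(z,w)$ and $x$ for the coordinates at $p_1$, normalized by \eqref{cubic}. Fix an integer $m>40(4k+2n+2)$, and put
$$
s=16m,\qquad \rho=h^{2/5},\qquad r=h^{3/8},\qquad \sigma=r^{-3}=h^{-9/8}.
$$

\emph{The weight.} Let $\chi_\nu$ be fixed cut-off functions with small disjoint supports, equal to $1$ near $p_\nu$. Put
$$
\psi=\tfrac12\sum_\nu\chi_\nu\log(|\zeta^\nu|^2+\rho^2).
$$
This is admissible. The function $\Phi=\frac12\log(|\zeta|^2+\rho^2)$ is plurisubharmonic on $\C^{n+1}$, with gradient $O(\rho^{-1})$. Formula \eqref{chain} holds for $\zeta^\nu$ up to products of flat functions with first and second derivatives of $\Phi$. These derivatives are $O(|\zeta^\nu|^{-2})$, so the products are bounded uniformly in $h$. Hence $\He\psi\geq-C_1(\rho^{-1}\Le+1)$. Since $\rho^{-1}=o(h^{-1})$, the admissible weight
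$$
\phi=(K_s+C_1m)\lambda+m\psi
$$
satisfies \eqref{pos} for small $h$. Moreover $e^\mu\leq Ch^{-m}$.

\emph{The approximate CR function.} Let $\chi$ be supported in $\{|x|<1\}$ and equal to $1$ on $\{|x|\leq1/2\}$. For a fixed polynomial $\gamma=\gamma(\zeta)$, put
$$
g=\chi(x/r)\,e^{i\sigma w}\gamma,\qquad G=\dib_bg,\qquad f=e^{-\phi}G .
$$
By \eqref{cubic}, on $\{|x|\leq r\}$ we have $|\partial^\alpha e^{-\sigma\Im w}|\leq Cr^{-2|\alpha|}$ for all $\alpha$, including $\alpha=0$. Since $\dib_b\zeta$ is flat at $p_1$, the form $G$ equals $e^{i\sigma w}\gamma\,\dib_b(\chi(x/r))$ up to a term which is $O(h^\infty)$ with all its derivatives. The main term is supported in $\{r/2\leq|x|\leq r\}$, where $e^{-\phi}\leq Cr^{-m}$. Therefore $\|G\|_s\leq Cr^{-1}(h\sigma)^s$, and
$$
f=e^{i\sigma t}b,\qquad \operatorname{supp}b\subset\{|x|\leq r\},\qquad|\partial^\alpha b|\leq Cr^{-m-1}(r\sigma)^{|\alpha|}.
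$$
It follows that the ordinary Fourier transform of $f$ is $O(h^\infty\langle\xi\rangle^{-\infty})$ outside the ball $|\xi-\sigma\,dt|\leq r^{1/2}\sigma$. Since $dt=\theta$ at $p_1$ and $h\sigma=h^{-1/8}\to\infty$, we obtain
$$
\|f\|_{\pm s}\leq Cr^{-m-1}h^{\mp s/8},\qquad\|(I-P^+)f\|=O(h^\infty).
$$

\emph{The correction.} Let $U$ be given by Lemma~\ref{solve}. Since $s/4=4m$, estimate \eqref{fine} gives $\|e^{-\phi}U\|\leq Cr^{-m-1}$. On the ball $B_\nu$ of center $p_\nu$ and radius $h^2\leq\rho$ we have $e^\phi\leq C\rho^m$. As $\rho/r=h^{1/40}$, we get
$$
\|U\|_{L^2(B_\nu)}\leq Ch^{m/40-1}.
$$
On the other hand, \eqref{crude} gives $\|U\|_{H^s}\leq Ch^{-4m-1}\sigma^s$, that is,
$$
h^{2s}\|U\|_{H^s}\leq Ch^{10m-1}.
$$
By the Sobolev inequality rescaled to $B_\nu$, for $|\alpha|\leq k$,
\begin{equation}\label{small}
\begin{split}
|\partial^\alpha U(p_\nu)|&\leq Ch^{-2k-2n-1}\big(\|U\|_{L^2(B_\nu)}+h^{2s}\|U\|_{H^s}\big)\\
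&\leq Ch^{m/40-2k-2n-2}=o(\sigma^{-k}).
\end{split}
\end{equation}

\emph{Conclusion.} Let $g_j$ and $U_j$ correspond to $\gamma=w^jq_1(\zeta)$, for $0\leq j\leq k$. The function $\sum_j\frac{(-i\sigma)^j}{j!}g_j$ has the $k$-jet of $q_1(\zeta)$ at $p_1$ and vanishes near the other points. By \eqref{small}, the $k$-jets of
$$
F_h=\sum_{j=0}^k\frac{(-i\sigma)^j}{j!}(g_j-U_j)\in\mathcal O^s
$$
at $p_1,\dots,p_l$ converge to the prescribed ones as $h\to0$. By Lemma~\ref{dense}, the prescribed jets are then limits of jets of smooth CR functions. The jets of smooth CR functions at $p_1,\dots,p_l$ form a subspace of a finite-dimensional space. This subspace is closed, so it contains the prescribed jets.
\end{proof}

\section{Manifolds of finite type}
Formal CR coordinates at $p$ identify $M$, to infinite order, with a hypersurface $\Im w=\Theta(z,\Re w)$ of $\C^{n+1}$. Its Taylor series is determined up to formal biholomorphisms, so the order of contact with holomorphic curves has an intrinsic meaning. We say that $M$ has \emph{finite type} if none of these formal hypersurfaces contains a nonsingular formal holomorphic curve through $0$. This holds, in particular, if every point has finite D'Angelo type.

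\begin{Thm}\label{ft}
Let $M$ be a smooth, compact, connected, abstract CR manifold of hypersurface type, pseudoconvex-oriented and of finite type. Then $M$ has a strictly plurisubharmonic function. Consequently, if $\dim M\geq5$, or if $\dim M=3$ and $\dib_b$ has closed range, then $M$ embeds in some $\C^N$ and is the smooth boundary of a complex manifold.
\end{Thm}

\begin{Rem}
The $3$-dimensional embedding is Christ's theorem \cite{Ch89}. The proof below adapts to abstract manifolds several arguments known for hypersurfaces. The duality is that of Sibony \cite{S18}, and the spaces $\mathcal D_q$ come from the Levi core of Dall'Ara and Mongodi \cite{DM23}. The bracket and parity arguments go back to Diederich and Forn\ae ss \cite{DF78}. Formal orbits are used in a similar way by Zaitsev \cite{Za24}.
\end{Rem}

\begin{proof}
By Theorem~\ref{main}, only the first assertion needs proof. Suppose that there is no strictly plurisubharmonic function. We construct a formal complex submanifold of positive dimension in $M$.

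\emph{A null vector field.} Let $\mathcal N$ be the compact set of unit vectors $L\in T^{1,0}M$ with $\Le(L,L)=0$. The subspace of $C(\mathcal N)$ formed by the functions $\He\phi(L,L)$ misses the open cone of positive functions. By Hahn--Banach, it is annihilated by a probability measure on $\mathcal N$. Let $Z\subset M$ be the projection of the support of this measure, and let $I$ be the ideal of smooth real functions vanishing on $Z$. For $a\in I$ we have $\He(a^2)(L,L)=4|La|^2$ over $Z$, so $La=0$ on the support of the measure. Hence
$$
\mathcal D_q=\{L\in T^{1,0}_qM:\ \Le(L,\cdot)=0,\ La=0\text{ for all }a\in I\}
$$
is nonzero for every $q\in Z$.

Choose a point of $Z$ where $\dim\mathcal D_q$ is minimal, and a maximal set of the defining linear equations which is independent there. In a neighborhood $\Omega$ of this point, these equations define a smooth subbundle whose fiber at each $q\in Z$ is $\mathcal D_q$. We now work in $\Omega$. Take a nowhere vanishing section $L$ of this subbundle, and let $\mathfrak g$ be the real Lie algebra generated by $\Re L$ and $\Im L$.

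\emph{The brackets are complex tangential.} Consider the real vector fields which preserve $I$ and which, on $Z$, lie in the kernel of $d\theta|_{T^\C M}$. They include $\Re L$ and $\Im L$. We claim that they form a Lie algebra.

Let $X,X'$ be two of them. Subtracting $\theta(X)T$ and $\theta(X')T$ changes neither the fields nor their bracket on $Z$. So we may assume that they are sections of $T^\C M$. On $Z$ we have $\theta([X,X'])=-d\theta(X,X')=0$. For a section $Y$ of $T^\C M$, the identity $d^2\theta=0$ reads
\begin{align*}
d\theta([X,X'],Y)={}&X\,d\theta(X',Y)-X'd\theta(X,Y)+Y\,d\theta(X,X')\\
&+d\theta([X,Y],X')-d\theta([X',Y],X).
\end{align*}
The first two terms vanish on $Z$ because $X$ and $X'$ preserve $I$. The last two vanish because $[X,Y]$ and $[X',Y]$ lie in $T^\C M$ on $Z$. As for the third, the form $d\theta(\cdot,J\cdot)$ is symmetric and semidefinite on $T^\C M$. Thus $d\theta(X,JX)$ and $d\theta(X',JX')$ vanish to second order on $Z$, and by Cauchy--Schwarz so does $d\theta(X,X')$. This proves the claim. In particular, every $X\in\mathfrak g$ preserves $I$ and satisfies $\theta(X)\in I$.

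\emph{The formal orbit.} Choose $p\in Z\cap\Omega$ where $\dim(\mathfrak g_p+J\mathfrak g_p)$ is maximal. Take $X_1,\dots,X_e\in\mathfrak g$ giving a basis of $\mathfrak g_p$. Let $O$ be the formal submanifold parametrized by $\exp(t_eX_e)\cdots\exp(t_1X_1)p$. By the Poincar\'e--Birkhoff--Witt theorem, a formal series vanishes on $O$ exactly when it vanishes at $p$ together with all its iterated $\mathfrak g$-derivatives. Hence $\mathfrak g$ is tangent to $O$ and spans $TO$, and the elements of $I$ vanish on $O$.

It follows that $TO\subset T^\C M$. Also $TO+JTO$ has constant rank along $O$, since the minors which express this belong to $I$. In formal CR coordinates at $p$, $O$ is thus a formal CR submanifold of $\C^{n+1}$. It is therefore generic in a formal complex submanifold $V$, its intrinsic complexification. Along $O$ we have $TV=TO+JTO\subset T^\C M$, and $\dim V\geq1$.

Change the formal CR coordinates so that $V=\{z''=0,\ w=0\}$, where $z=(z',z'')$, and put $\Phi(z')=\Theta(z',0,0)$. Let $\cJ$ be the ideal of $O$ in the ring of formal series on $V$. We identify smooth functions with their Taylor series when we speak of $\cJ$. Both $\Phi$ and $d\Phi$ vanish along $O$, so $\Phi\in\cJ^2$. It remains to show that $\Phi$ is flat, for then $V$ lies in the formal hypersurface and the type is not finite.

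\emph{Flatness of $\Phi$.} Suppose that $\Phi\in\cJ^k\setminus\cJ^{k+1}$ with $k\geq2$. Put $\omega=dd^c\Phi$, normalized so that for real vector fields on $V$
\begin{equation}\label{ddc}
\omega(X,Y)=Y(JX\Phi)-X(JY\Phi)+(J[X,Y])\Phi .
\end{equation}
At the point of the hypersurface over $(z',0,0)$, a vector $\xi\in T^{1,0}V$ becomes complex tangential after the addition of $O(|\partial\Phi(\xi)|)\,\partial_w$. The Levi form of the hypersurface is nonnegative up to flat terms. Hence, for each smooth $X$,
\begin{equation}\label{almost}
\omega(X,JX)\geq-C(|X\Phi|+|JX\Phi|)-\text{flat}.
\end{equation}

Choose smooth real coordinates $(x,y)$ on $V$ with $\cJ=(y)$. We use the following parity remark: \emph{if $j$ is odd, $a\in\cJ^j$ and $a\geq-C|y|^{j+1}-\text{\rm flat}$, then $a\in\cJ^{j+1}$.} Indeed, the part of $a$ of degree $j$ in $y$ is odd in $y$, so its modulus is at most $C|y|^{j+1}+\text{flat}$. Taking $|y|=|x|^N$, with $N$ arbitrary, shows that its coefficients are flat in $x$.

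Suppose first that $k$ is odd. For $X$ tangent to $O$, \eqref{ddc} gives $\omega(X,JX)\equiv(JX)^2\Phi$ modulo $\cJ^{k-1}$, and this belongs to $\cJ^{k-2}$. By \eqref{almost} and the parity remark, it belongs to $\cJ^{k-1}$. Since $O$ is generic, the fields $JX$ span its normal bundle. So all second $y$-derivatives of $\Phi$ lie in $\cJ^{k-1}$. Hence $\Phi\in\cJ^{k+1}$, a contradiction.

Suppose now that $k$ is even. Let $\mathcal B$ be the $J$-invariant module of vector fields $X$ with $X\Phi\in\cJ^k$ and $JX\Phi\in\cJ^k$. For $X\in\mathcal B$, \eqref{ddc} gives $\omega(X,JX)\in\cJ^{k-1}$. By \eqref{almost} and the parity remark, $\omega(X,JX)\in\cJ^k$. By polarization, $\omega(X,Y)\in\cJ^k$ for all $X,Y\in\mathcal B$. If moreover $X$ and $Y$ are tangent to $O$, then \eqref{ddc} shows that $(J[X,Y])\Phi\in\cJ^k$, so $[X,Y]\in\mathcal B$.

Thus the fields of $\mathcal B$ which are tangent to $O$ form a Lie algebra. This algebra contains any extensions to $V$ of $\Re L|_O$ and $\Im L|_O$, because these fields are complex tangential to $O$. It therefore spans $T_pO$. By $J$-invariance, $\mathcal B$ spans $T_pV$, and so contains every vector field near $p$. Then all first derivatives of $\Phi$ lie in $\cJ^k$, and again $\Phi\in\cJ^{k+1}$. This contradiction completes the proof.
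\end{proof}

\end{document}
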